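# The finite flag-transitive generalized octagons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite thick generalized octagon with a flag-transitive automorphism group is a Ree–Tits octagon or the dual of one. No primitivity assumption is made. This settles the octagon case of the classification problem for finite flag-transitive generalized polygons.

## 1. Introduction

A *generalized $n$-gon* is a point–line geometry whose incidence graph has diameter $n$ and girth $2n$. It is *thick* if all valencies are at least 3. By the Feit–Higman theorem, finite thick examples with $n\ge3$ have $n\in\{3,4,6,8\}$. Classifying those with a group transitive on *flags* (incident point–line pairs) is Problem 7 in Van Maldeghem's list of open problems [14, Appendix E]. For $n=6$ and $n=8$, the conjecture is that only the classical examples occur [11, §1]. We prove this for $n=8$.

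**Theorem.** *Let $G$ be a flag-transitive group of automorphisms of a finite thick generalized octagon $\Gamma$. Then, up to duality, $\Gamma$ is the Ree–Tits octagon of order $(q,q^2)$ for some odd power $q$ of $2$, and $G$ is almost simple with socle ${}^2F_4(q)'$.*

### Previous results

- Buekenhout and Van Maldeghem classified the point-distance-transitive polygons [5]. They also showed that no almost simple group whose socle is sporadic, or alternating of degree less than 14, is point-transitive on a finite thick hexagon or octagon [4]; see [2, §3].
- Schneider and Van Maldeghem [11] showed that a flag-transitive, point-primitive and line-primitive group of such a hexagon or octagon is almost simple of Lie type. Bamberg, Glasby, Popiel, Praeger and Schneider [2] obtained this from point-primitivity alone.
- Assuming point-primitivity, Morgan and Popiel [10] dealt with the Suzuki and Ree groups. Glasby, Pierro and Praeger [8] excluded $\mathrm{PSL}_n(q)$ with reducible point stabilizer.
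- Burness, Feng and Lu [6] recently classified the flag-transitive *quadrangles* whose group is primitive on both points and lines.

To our knowledge, the classification of flag-transitive octagons was open even for primitive groups, and without primitivity there was no reduction to almost simple groups. We make no claim about the remaining cases $n=3,4,6$.

### Method

Our basic principle resembles the device behind the classification of rank 3 affine partial linear spaces by Bamberg, Devillers, Fawcett and Praeger [1, §2.8]. An element fixing two points of a line preserves that line, so well-chosen elements of a two-point stabilizer, typically unipotent ones, control the line. In an octagon the same holds for every path of length at most 7. Applied to root elements, this recovers the building of the group without any list of maximal subgroups.

We combine this with girth arguments for commuting elements, as in [2, 11], and with a $p$-modular form of the trace method of Higman and Benson [3, 13].

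We use the classification of finite simple groups, the result of [4] quoted above, the maximal subgroups of the Tits group, and standard facts about groups of Lie type.

## 2. Preliminaries

We identify $\Gamma$ with its incidence graph, so flags are edges. Lines have $s+1$ points, and points lie on $t+1$ lines. The following facts are due to Feit–Higman and Higman; see [14, §§1.5, 1.7].

We have $s\le t^2$, $t\le s^2$, and $u:=st=2k^2$ for an integer $k\ge2$. For $i\in\{-1,0,1\}$ put
$$\theta=(s+1)(t+1),\qquad h_i=u+1+2ki,\qquad \theta_i=\theta-h_i=s+t-2ki,$$
and let
$$H=h_{-1}h_0h_1=(u+1)(u^2+1).$$
There are $(s+1)H$ points, $(t+1)H$ lines and $\theta H$ flags. If $B$ is the incidence matrix, then $Q=BB^{\mathsf T}$ has the simple eigenvalue $\theta$, and its other eigenvalues are $\theta_{-1},\theta_0,\theta_1,0$.

Note that $0<\theta_i<\theta$, and that the $h_i$ are pairwise coprime and coprime to $2u$. Since $st$ is even, the number of points or the number of lines is odd. Hence **every 2-group of automorphisms fixes a vertex**.

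A walk is *reduced* if it never immediately retraces an edge. A reduced walk of length at most 8 is a shortest path, and it is the unique one if its length is at most 7. This gives our basic principle.

**(P)** *An automorphism that fixes both ends of a reduced walk of length at most 7 fixes every vertex of the walk.*

**Lemma 2.1.** *Let $v_0,\dots,v_d$ be a reduced walk with $d\ge1$. Let $a$ be an automorphism fixing $v_0$ but not $v_1$, and $b$ one fixing $v_d$ but not $v_{d-1}$. Put $y_{2r}=v_0^{(ab)^r}$ and $y_{2r+1}=v_d^{(ab)^r}$.*

1. *If $a$ fixes $y_m$, where $m\ge1$, then $md\ge8$. In particular, if $ab=ba$ then $d\ge4$.*
2. *The order of $ab$ is at least $8/d$.*

*Proof.* Follow the given walk, and then its image under $b$ backwards. This leads from $v_0$ to $v_0^b=v_0^{ab}$. Concatenate the images of this walk under the successive powers of $ab$. The result is reduced, since $v_{d-1}^b\ne v_{d-1}$ and $v_1^{ab}\ne v_1^b$, and it reaches $y_m$ after $md$ steps. Now (P) gives (1), where the commuting case is $m=2$. The girth gives (2). ∎

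**Lemma 2.2.** *Consider a finite point–line geometry for which $Q=BB^{\mathsf T}$ has integer eigenvalues. For $\lambda\neq0$, let $\chi_\lambda$ be the character of the automorphism group on the $\lambda$-eigenspace.*

1. *Let $p$ be prime, and let $g\ne1$ be a $p$-element with $\langle g\rangle$ semiregular on points or on lines. If $c\not\equiv0\pmod p$, then $\sum_{\lambda\equiv c}\chi_\lambda(g)=0$.*
2. *Let $X$ be a union of conjugacy classes of a flag-transitive group, and let $F\in\mathbb Z[x]$ with $F(0)=0$. Then the number of flags divides $\sum_{g\in X}\operatorname{tr}(gF(Q))$.*

*Proof.* (1) The matrices $BB^{\mathsf T}$ and $B^{\mathsf T}B$ give the same characters $\chi_\lambda$, so we may assume semiregularity on points. The projection onto the sum of the eigenspaces with $\lambda\equiv c$ is a polynomial in $Q$ over $\mathbb Z_{(p)}$. It therefore cuts out a direct summand of a free module over the local ring $\mathbb Z_{(p)}\langle g\rangle$. This summand is free, so its character vanishes at $g$.

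(2) For $r\ge1$, the sum $\sum_{g\in X}\operatorname{tr}(gQ^r)$ counts pairs consisting of an element $g\in X$ and a walk of length $2r$ from a point $x$ to $x^g$. Every flag is the first edge of the walk in the same number of pairs. ∎

**Lemma 2.3.** *Let $p$ be a prime dividing both the number of points and the number of lines of $\Gamma$. Then $p\nmid2u$, and one of the following holds.*

- *(A) $p$ divides $s+1$ and $t+1$, and $p\nmid H$.*
- *(B) $p$ divides some $h_i$, and $p\nmid\theta$.*
- *(C) $p$ divides some $h_i$ and exactly one of $s+1$, $t+1$.*

*Let $g$ be as in Lemma 2.2(1). In case (A), $\operatorname{tr}(gQ)=\theta$. In cases (B) and (C) there is an index $j$, independent of $g$ and equal to $i$ in case (C), such that*
$$\operatorname{tr}\big(gQ(Q-\theta_j)\big)=h_i(\theta+\theta_i-\theta_j).\tag{1}$$

*Proof.* If $p$ divides $s+1$ and $t+1$, then $u\equiv1\pmod p$, so $p$ is odd and $H\equiv4$. Otherwise $p\mid H$. This gives the three cases and $p\nmid2u$. In particular, the three $\theta_l$ are distinct modulo $p$.

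In case (A), no $\theta_l$ is congruent to $0\equiv\theta$. So all $\chi_{\theta_l}(g)$ vanish, by Lemma 2.2(1).

In case (C), $\theta\equiv\theta_i\equiv0$. So $\chi_{\theta_l}(g)=0$ for $l\neq i$, and (1) holds with $j=i$.

In case (B), $\theta\equiv\theta_i\not\equiv0$, so $\chi_{\theta_i}(g)=-1$. Name the other indices $j,l$ so that $\theta_l\not\equiv0$. Then $\chi_{\theta_l}(g)=0$, and the trace equals $\theta(\theta-\theta_j)-\theta_i(\theta_i-\theta_j)$, which is (1). ∎

We also need a version for quadrangles.

**Lemma 2.4.** *Let $\Delta$ be the incidence graph of a generalized quadrangle of order $(r,r)$ with $r\ge2$, and let $p$ be an odd prime.*

1. *If $g\in\operatorname{Aut}\Delta$ has order $p$ and fixes no vertex, then $g$ moves some vertex to distance 2.*
2. *If $K\le\operatorname{Aut}\Delta$ is transitive on ordered pairs of adjacent vertices, then $O_p(K)=1$.*

*Proof.* (1) There are $(r+1)(r^2+1)$ points, and $Q$ has eigenvalues $(r+1)^2$, $2r$, $0$. The element $g$ preserves the bipartition, so $p$ divides exactly one of $r+1$ and $r^2+1$. By Lemma 2.2(1), $\chi_{2r}(g)$ is $0$ or $-1$ respectively. So $\operatorname{tr}(gQ)$ is $(r+1)^2$ or $r^2+1$ respectively. It is nonzero, which proves (1).

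(2) Suppose $E\neq1$ is an elementary abelian normal $p$-subgroup of $K$. If $E$ is not semiregular, some $a\in E$ fixes a vertex $v$ and moves a neighbour $w$. By transitivity, some $b\in E$ fixes $w$ and moves $v$. But $b$ fixes $w$ and $w^a$, hence their unique common neighbour $v$.

So $E$ is semiregular, and $|E|$ divides $r+1$ or $r^2+1$. Then $\sum_{1\ne g\in E}\operatorname{tr}(gQ)$ is positive and at most $r(r+1)^2$ or $r^2(r^2+1)$ respectively. This is less than the number $(r+1)^2(r^2+1)$ of flags, contrary to Lemma 2.2(2). ∎

## 3. Reduction to almost simple groups

From now on, $G$ is flag-transitive on $\Gamma$.

**Proposition 3.1.** *$G$ has no nontrivial soluble normal subgroup.*

*Proof.* Suppose $E\ne1$ is an elementary abelian normal $p$-subgroup. If $E$ is not semiregular on vertices, some $a\in E$ fixes a vertex $v$ and moves a neighbour $w$. Let $v'\neq v$ be another neighbour of $w$. By flag-transitivity, some $b\in E$ fixes $v'$ and moves $w$. This contradicts Lemma 2.1(1).

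So $E$ is semiregular, and we apply Lemmas 2.3 and 2.2(2) with $X=E\setminus\{1\}$. In case (A), $H$ divides $|E|-1$, whereas $|E|\le s+1$.

In cases (B) and (C), $|E|\le h_i$, and the right side of (1) lies strictly between $0$ and $2\theta h_i$. Hence $\theta H<2\theta h_i^2$, so $h_{-1}h_0<2h_1$. This is false, since $h_{-1}\ge5$ and $h_1<2h_0$. ∎

**Proposition 3.2.** *$G$ is almost simple.*

*Proof.* The socle is a product $T_1\times\dots\times T_c$ of nonabelian simple groups. Suppose $c\ge2$.

Give an ordered pair $(v,w)$ of adjacent vertices the *colour* $i$ if $(T_i)_v$ does not fix $w$. A priori a pair may have several colours or none. Every colour occurs, because $T_i$ contains an involution and this fixes a vertex. By duality and flag-transitivity, we may assume that every (point, line) pair has a colour.

By Lemma 2.1(1) with $d=2$, all pairs $(x,L)$ with a given line $L$ have one and the same colour. Call it the colour of $L$. If the (line, point) pairs had colours, then points would have colours in the same way. By Lemma 2.1(1) with $d=1$, adjacent vertices would have equal colours, and only one colour would occur. Therefore $(T_i)_L$ fixes every point of $L$, for all $i$ and $L$.

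By connectedness and flag-transitivity, the lines through each point fall into $e\ge2$ colour classes of a common size $\nu$. So $t+1=e\nu$. Also $\nu\ge2$, since $(T_i)_x$ preserves colours and moves each line of colour $i$ through $x$.

Choose a point $x$ on a line of colour 1, and put $R=(T_1)_x$. Delete all lines of colour 1, and let $\Sigma$ be the component containing $x$. Adjacent vertices of $\Sigma$ have the same stabilizer in $T_1$. Hence $\Sigma$ is a component of the fixed subgraph of $R$. In $\Sigma$, lines have valency $s+1$ and points have valency at least 2.

All points of $\Sigma$ have the same valency in $\Sigma$. Indeed, take collinear points $y,y'\in\Sigma$. Starting from their line and passing through a third point, follow a reduced walk of length 7 in $\Sigma$. Its end $z$ is at distance 8 from both $y$ and $y'$. The relation "at distance 6" gives $R$-equivariant bijections from the neighbours of $z$ to those of $y$ and to those of $y'$. So the common valency is that of $x$, namely $t+1-\nu$.

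Counting points at distance 7 from a line shows that $\Sigma$ has at least $(s+1)s^3(t-\nu)^3$ points. From each of them there start $\nu st$ reduced walks of length 3 whose first step leaves $\Sigma$. All these walks have different ends, by (P) applied to $R$. Thus
$$(t+1)H\ge(s+1)s^3(t-\nu)^3\,\nu st .$$
Since $t\ge3$ and $H<\frac87u^3$, this gives
$$s(s+1)\,\nu\,(1-\nu/t)^3<32/21.$$
Now $\nu\ge2$ and $1-\nu/t\ge1/3$, so $s\le4$. The possible orders with $s\le4$ are $(2,4)$, $(3,6)$, $(4,2)$ and $(4,8)$. Only the last has $t+1$ composite. There $\nu=3$, and the inequality fails. ∎

Let $T$ denote the socle of $G$.

## 4. Alternating groups, sporadic groups and the Tits group

By [4], $T$ is neither sporadic nor alternating of degree less than 14.

**Proposition 4.1.** *$T\not\cong A_m$ for $m\ge14$.*

*Proof.* Suppose $G=A_m$ or $S_m$. Let $D_v$ be the set of double transpositions fixing the vertex $v$. A product of two double transpositions has order at most 6. By Lemma 2.1(2) with $d=1$, and duality, we may therefore assume that $D_L\subseteq D_x$ for every flag $(x,L)$.

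For distinct collinear points $x,y$, an element of $D_x\setminus D_y$ then moves the line $xy$. So Lemma 2.1(2) with $d=2$ gives:
$$\text{if } a\in D_x\setminus D_y\text{ and } b\in D_y\setminus D_x,\text{ then } ab\text{ has order at least }4.\tag{2}$$

A Sylow 2-subgroup fixes a vertex. Hence for each point $x$ there is a set $\mu_x$ of $\lfloor m/2\rfloor\ge7$ disjoint transpositions whose pairwise products lie in $G_x$. The coset $G_x\rho$ in $S_m$ is the same for all $\rho\in\mu_x$. Let $Y_x$ be the set of transpositions in this coset. For $\sigma\in Y_x$ and any transposition $\tau$, we have $\tau\sigma\in G_x$ if and only if $\tau\in Y_x$.

*Claim.* If $\tau,\sigma_1,\sigma_2$ are disjoint transpositions and $\tau\sigma_1,\tau\sigma_2\in G_x$, then $\tau\in Y_x$.

We may assume $\tau\notin\mu_x$. Some $\rho\in\mu_x$ then shares exactly one letter with $\tau$, and is disjoint from $\sigma_1$, say. Choose $\rho'\in\mu_x$ disjoint from $\tau$ and $\sigma_1$. Then $\tau\rho=(\tau\sigma_1\rho\rho')^4\in G_x$, proving the claim.

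By the claim, $Y_x$ does not depend on the choice of $\mu_x$, so $Y_{x^g}=Y_x^g$. If all the $Y_x$ were equal, they would contain every transposition, and $T$ would fix every point. So there are collinear points $x,y$ with $Y_x\ne Y_y$. Fix $\tau'\in Y_y\setminus Y_x$. We may assume $\tau'\in\mu_y$: otherwise conjugate $\mu_y$ by $\tau'\rho\in G_y$, where $\rho\in\mu_y$ meets $\tau'$.

Suppose some $\tau\in Y_x\setminus Y_y$ is disjoint from $\tau'$. At least three members of $\mu_x$ are disjoint from $\tau$ and $\tau'$. By the claim, one of them, $\sigma$, has $\tau\sigma\notin G_y$. At least two members of $\mu_y$ are disjoint from $\tau,\tau',\sigma$. By the claim, one of them, $\sigma'$, has $\tau'\sigma'\notin G_x$. The commuting involutions $\tau\sigma$ and $\tau'\sigma'$ contradict (2).

So every member of the nonempty set $Y_x\setminus Y_y$ meets $\tau'$. Take such a member $\tau$, and take $\sigma\in\mu_x$ disjoint from $\tau$ and $\tau'$. Then $\sigma\in Y_y$. The elements $a=\tau\sigma$ and $b=\tau'\sigma$ have a product of order 3, contradicting (2). ∎

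**Proposition 4.2.** *The Theorem holds if $T={}^2F_4(2)'$.*

*Proof.* Here $|G|$ divides $2^{12}\cdot3^3\cdot5^2\cdot13$, and $H$ divides $|G|$. This forces $u=8$. Up to duality there are 1755 points, 2925 lines and 8775 flags. Since $|G:T|\le2$, the group $T$ is flag-transitive, and a Sylow 2-subgroup $S$ of $T$ fixes a flag $(x,L)$.

By [7], $T$ has two classes of maximal subgroups of odd index. They have shapes $2.[2^8].5.4$ and $2^2.[2^8].S_3$, and indices 1755 and 2925. It follows that $S$ is self-normalizing and lies in exactly one member of each class. These two subgroups must be $T_x$ and $T_L$. So $\Gamma$ is their coset geometry, the Ree–Tits octagon of order $(2,4)$. ∎

## 5. Lie type: a Sylow subgroup fixes a vertex

By the classification of finite simple groups, we may now assume that $T$ is a simple group of Lie type with a split BN-pair in characteristic $p$. (We regard $G_2(2)'$ as $\mathrm{PSU}_3(3)$, and ${}^2G_2(3)'$ as $\mathrm{PSL}_2(8)$.) Let $U$ be a Sylow $p$-subgroup of $T$.

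We use the following standard facts; see [9, Chapter 2 and §3.1]. For twisted groups, roots and root groups $X_\alpha$ are those of the building of $T$.

**(L1)** Fix an apartment. Each vector $\lambda$ in the real span of the roots defines a parabolic subgroup $P_\lambda$, with
$$O_p(P_\lambda)=\langle X_\alpha:(\alpha,\lambda)>0\rangle,\qquad O^{p'}(P_\lambda)=\langle X_\alpha:(\alpha,\lambda)\ge0\rangle .$$
If $(\alpha,\lambda)=0$, then $X_\alpha$ lies in a Levi complement. If $(\alpha,\lambda)<0$, then $X_\alpha\cap P_\lambda=1$. Any two parabolic subgroups have the form $P_\lambda,P_\mu$ for a suitable apartment.

**(L2)** For $1\ne a\in X_\alpha$ there are nonidentity $b',b\in X_{-\alpha}$ such that $b'ab$ permutes the root groups as the reflection in $\alpha$ permutes the roots.

**(L3)** If $U\le Y\le T$, then $O^{p'}(Y)=O^{p'}(P)$ for a unique parabolic subgroup $P$.

**(L4)** (Borel–Tits) If $R=O_p(N_T(R))$, then $N_T(R)$ is parabolic.

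**Lemma 5.1.** *If $U$ fixes a vertex, then $U$ fixes a flag.*

*Proof.* By duality, assume that $U$ fixes a point. Let $x\ne y$ be points on a line $L$. By (L3) and (L1), we can write $O^{p'}(T_x)=O^{p'}(P_\lambda)$ and $O^{p'}(T_y)=O^{p'}(P_\mu)$.

We claim that $X_\alpha$ fixes $L$ whenever $(\alpha,\lambda)>0$. If $(\alpha,\mu)\ge0$, then $X_\alpha$ fixes $x$ and $y$, hence $L$. So let $(\alpha,\mu)<0$, and suppose that $a\in X_\alpha$ moves $L$.

Take $b',b$ as in (L2). The group $X_{-\alpha}$ fixes $y$, so $X_\alpha$ fixes $y^{b'ab}=y^{ab}$. Also $x^b\ne x$, since $b$ is a $p$-element outside $P_\lambda$. Apply $b$ to the reduced walk $y,L,x,L^a,y^a$. According as $L^b\ne L$ or $L^b=L$, we see that
$$x,\ L,\ y,\ L^b,\ x^b,\ L^{ab},\ y^{ab}\qquad\text{or}\qquad x,\ L,\ x^b,\ L^{ab},\ y^{ab}$$
is a reduced walk. Both of its ends are fixed by $a$, so $a$ fixes $L$ by (P). This proves the claim.

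For small $\varepsilon>0$, choose a Weyl chamber whose closure contains $\lambda+\varepsilon\mu$. Each of its positive roots satisfies either $(\alpha,\lambda)>0$ or $(\alpha,\lambda)=0\le(\alpha,\mu)$. All these root groups fix $x$ and $L$, and they generate a conjugate of $U$. ∎

**Proposition 5.2.** *The Theorem holds if $U$ fixes a vertex.*

*Proof.* Let $U$ fix the flag $(x,L)$. For each vertex $v$, write $O_v=O^{p'}(T_v)=O^{p'}(P_v)$ with $P_v$ parabolic. Let $\alpha_i$ be the simple roots for $U$, and put $K_i=\langle X_{\alpha_i},X_{-\alpha_i}\rangle$. If $U$ fixes $v$, put $J(v)=\{i:K_i\le T_v\}$. Then $O_v=\langle U,K_i:i\in J(v)\rangle$.

Let $(m_{ij})$ be the Coxeter matrix, with $m_{ii}=1$. For a reduced walk $v_0,\dots,v_d$ fixed by $U$, we claim:
$$i\in J(v_0)\setminus J(v_1),\quad j\in J(v_d)\setminus J(v_{d-1})\quad\Longrightarrow\quad m_{ij}\,d\ge8.\tag{3}$$
Choose $a\in K_i$ and $b\in K_j$ representing the simple reflections. Since $K_i=\langle X_{\alpha_i},a\rangle$, the element $a$ moves $v_1$. Likewise $b$ moves $v_{d-1}$. If $m_{ij}=2r$, then $(ab)^r$ normalizes $K_i$. If $m_{ij}=2r+1$, then $(ab)^r$ conjugates $K_j$ to $K_i$. In both cases $K_i$ fixes the vertex $y_{m_{ij}}$ of Lemma 2.1, and (3) follows.

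If $O_x=O_L$, this nontrivial group is normal in $\langle G_x,G_L\rangle=G$ and fixes a flag, which is impossible.

Suppose $O_L<O_x$. Then $O_L<O_y$ for every point $y$ on $L$, so $U$ fixes all these points. Choose three of them, and for each choose an index in $J(y)\setminus J(L)$. By (3) with $d=2$, any two of these indices have $m_{ij}\ge4$. So the Coxeter diagram contains a triangle, which is impossible. Dually, $O_x<O_L$ is impossible.

Hence there exist $i\in J(x)\setminus J(L)$ and $j\in J(L)\setminus J(x)$. By (3), $m_{ij}\ge8$. Therefore $T={}^2F_4(q)$, and $P_x,P_L$ are the two maximal parabolic subgroups containing $U$.

The map $v\mapsto P_v$ is thus a $G$-equivariant graph homomorphism from $\Gamma$ to the building of $T$, which is the Ree–Tits octagon. It is injective on the neighbours of each vertex $v$: if distinct neighbours $w,w'$ had $P_w=P_{w'}$, then (P) would give $O_w\le O_v$. It maps them onto the neighbours of $P_v$, because $O_v$ is transitive on the latter. So it is a covering map between generalized octagons of the same order. These have equally many vertices, so it is an isomorphism. ∎

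## 6. Lie type: the remaining case

Let $(\Gamma,G)$ be a counterexample to the Theorem with as few vertices as possible. By the preceding sections, $T$ is as in §5 and $U$ fixes no vertex. So $p$ divides the numbers of points and lines, and Lemma 2.3 applies. In particular, $p$ is odd and $p\nmid st$.

**Lemma 6.1.** *The stabilizer in $T$ of a flag has order prime to $p$.*

*Proof.* Let $(x,L)$ be a flag, and suppose that a Sylow $p$-subgroup $R$ of $T_{x,L}$ is nontrivial. Let $\Sigma$ be its fixed subgraph. By Sylow's theorem, $N_G(R)$ is transitive on the edges of $\Sigma$. So $\Sigma$ has constant valencies $s'+1$ and $t'+1$, where $s'\equiv s$ and $t'\equiv t\pmod p$.

Thus $s',t'\ge1$. They are not both 1, since the number of points of $\Gamma$ would then be $8$ modulo $p$. By (P), $\Sigma$ is connected, with diameter 8 and girth 16. Up to duality there are two cases.

- (a) $\Sigma$ is a thick generalized octagon.
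- (b) $s'=1<t'$, and $\Sigma$ is obtained by subdividing each edge of the incidence graph $\Delta$ of a generalized quadrangle of order $(t',t')$; see [14, §1.6].

Let $K$ be the group induced by $N_G(R)$ on $\Sigma$. By Proposition 3.1 or Lemma 2.4(2), $O_p(K)=1$. Hence $O_p(N_T(R))$ fixes $(x,L)$, and so equals $R$. By (L4), $P=N_T(R)$ is parabolic, with $R=O_p(P)$.

In case (a), minimality shows that $K$ has a composition factor ${}^2F_4(2^f)'$. Since $G/T$ is soluble, so does $P$. But the nonabelian composition factors of $P$ are of Lie type in odd characteristic, a contradiction.

Consider case (b). Here $p\nmid s+1$, and $|T_L:T_{x,L}|$ divides $s+1$. So $R$ is a Sylow $p$-subgroup of $T_L$, and likewise of the stabilizer in $T$ of each line of $\Sigma$. Put
$$W=O^{p'}(T_L)=\langle R^a:a\in T_L\rangle .$$

We show that $O^{p'}(P)$ normalizes $W$. For $a\in T_L$, write $P=P_\lambda$ and $P^a=P_\mu$. For small $\varepsilon>0$, (L1) gives
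$$R\le O_p(P_{\lambda+\varepsilon\mu})\le\langle R,R^a\rangle\le T_L .$$
Since $R$ is a Sylow subgroup of $T_L$, the first inclusion is an equality. So every root orthogonal to $\lambda$ is orthogonal to $\mu$. The corresponding root groups normalize both $R$ and $R^a$, and together with $R$ they generate $O^{p'}(P)$. Thus $O^{p'}(P)$ normalizes every $\langle R,R^a\rangle$, and hence $W$.

Now $W$ is normal in $G_L$, and its subgroup $R$ fixes only two points of $L$. So $W$ fixes no point of $L$. By (P), every other line fixed by $W$ is at distance 8 from $L$. Hence each element of $O^{p'}(P)$ either fixes $L$ or moves it to distance 8. By transitivity of $N_G(R)$, the same holds for every line of $\Sigma$.

We may assume $R\le U\le P$. Since $U$ fixes no vertex, some $g\in U$ induces an automorphism of order $p$ on $\Sigma$. As $g\notin R$, it fixes no line of $\Sigma$. So it moves every line of $\Sigma$ to distance 8, and therefore every point of $\Sigma$ to distance at least 6. In $\Delta$, it moves every vertex to distance at least 3. This contradicts Lemma 2.4(1). ∎

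Put $n=|U|$. By Lemma 6.1, $n$ divides $\theta H$. We also have
$$\theta H\le|\operatorname{Aut}T|<n^3\log_pn.\tag{4}$$
The second inequality follows from the order formulas. Write $q=p^f$ for the field parameter.

- For $\mathrm{PSL}_2(q)$, we have $n=q$ and $|\operatorname{Aut}T|=fq(q^2-1)$.
- For ${}^2G_2(q)$, we have $n=q^3$ and $|\operatorname{Aut}T|<fq^7$.
- Otherwise the ambient algebraic group has $N\ge3$ positive roots and rank $r<N$. Then $n=q^N$ and $|\operatorname{Aut}T|<6fq^{2N+r}\le2fn^3$.

It follows that
$$n>\theta.\tag{5}$$
Indeed, otherwise (4) gives $H<\theta^2\log_3\theta$. For $u=8$ this reads $585<225\log_315$, which is false. For $u\ge18$ we have $\theta<2u$ and $H>u^3$, so it gives $u<4\log_3(2u)$, which is also false.

In case (A) of Lemma 2.3, $n$ divides $\theta$. In case (B), $n$ divides $h_i<\theta$. So (5) forces case (C). By duality, assume $p\mid t+1$ and $p\nmid s+1$, and write $h=h_i$.

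Then $T_L$ has order prime to $p$, so every $p$-subgroup of $T$ is semiregular on lines. By Steinberg's theorem [12, §15], $T$ has exactly $n^2-1$ nonidentity $p$-elements. By (1), each of them satisfies $\operatorname{tr}(gQ(Q-\theta_i))=\theta h$. Lemma 2.2(2) now shows that $\theta H$ divides $(n^2-1)\theta h$. Putting $M=H/h$, we have
$$p\mid\gcd(t+1,h),\qquad n\mid(t+1)h,\qquad M\mid n^2-1.\tag{6}$$

## 7. The arithmetic contradiction

It remains to show that (4), (5) and (6) are incompatible.

Write $h=\pi\gamma$, where $\pi$ is the $p$-part of $h$. Since $n>\theta>h$, we have $n=\beta\pi$, where $\beta$ is a power of $p$ with
$$\beta\mid t+1,\qquad\beta>\gamma,\qquad M\mid\beta^2h^2-\gamma^2.\tag{7}$$
The number $e=\min(\beta,\pi)$ divides both $t+1$ and $h$.

### Case 1: $h=u+1$

Here $e\mid s-1$. If $\pi\le\beta$, then $n\le(t+1)(s-1)<\theta$, contrary to (5). So $\pi\ge3\beta$ and $\beta^2\le(s-1)(t+1)<3u/2$.

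Since $M=u^2+1$, (7) gives $2u\beta^2-\gamma^2=c(u^2+1)$ for an integer $c$. This integer is positive, odd and less than 3, so $c=1$. Hence $2\beta^2>u$ and $u\mid\gamma^2+1$. But then
$$(u+1)^2=\pi^2\gamma^2>\tfrac92u(u-1),$$
which is false for $u\ge8$.

### Case 2: $h=u+1\pm2k$

Change the sign of $k$ if necessary, so that $h=u+1+2k$. Put $\bar h=u+1-2k$ and $z=2k+1$. Then
$$M=(u+1)\bar h,\qquad h=u+z,\qquad z^2+1=2h .$$
Every prime divisor of $h$ is therefore $1$ modulo 4. In particular, $p\ge5$.

Write $n^2-1=Mj$. Since $n$ and $M$ are odd, $8\mid j$, and so $n^2>8M$.

If $u=8$, then $t=4$, $h=5$, $n\le25$ and $M=117$, contradicting $n^2>8M$. If $u=18$, then $t+1\in\{4,7\}$, contradicting $p\equiv1\pmod4$. So $u\ge32$.

We need two further facts. First, $M\equiv4u\equiv-4z\pmod h$. Since $Mj\equiv-1$ and $z^2\equiv-1\pmod\pi$, the number $\pi$ divides the odd integer $4j+z$. Thus
$$\pi\le4j+|z|.\tag{8}$$

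Second, $h\equiv z-s\pmod{t+1}$, so $e\mid s-z$. We claim that
$$e\mid s^2+1\qquad\text{and}\qquad e\le2\sqrt u.\tag{9}$$
The divisibility follows from $z^2\equiv-1\pmod e$. The bound is clear if $t+1\le2\sqrt u$. Otherwise $t\ge4s-2$, so $s-1\le\frac12\sqrt u$. Also $s\ne z$, since $z$ is coprime to $u$. Hence $e\le|s-z|\le(\frac12+\sqrt2)\sqrt u<2\sqrt u$.

**Case 2a: $\pi\le\beta$.** Here $e=\pi$. From $\theta<n\le(t+1)\pi$ we get $t+1\ge\pi>s+1$, so $s<\sqrt u$. For $u\ge32$ we have $M>\frac34u^2$ and $(u+\sqrt u)^2<\frac32u^2$. Therefore
$$(t+1)^2\pi^2\ge n^2>8M>4(u+s)^2=4s^2(t+1)^2,$$
and so $\pi>2s$. Write $s^2+1=\pi d$. Neither 3 nor 4 divides $d$.

Suppose $d\le2$. Since $\pi\mid t+1$ and $t\le s^2$, either $2t=s^2-1$ or $t=s^2$. In the first case $2st=s(s^2-1)$ is not a square. In the second, $s$ is even, so $d=1$. Then (9) gives $s^2+1\le2s^{3/2}$, whence $s=2$ and $u=8$. Both cases are impossible.

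So $d\ge5$. Then $s^2+1\ge5(2s+1)$, so $s\ge11$. Since $11^2+1=2\cdot61$, in fact $s\ge12$. Also $n\le(t+1)\pi\le(s^2+1)^2/5$. By (4) and (9),
$$(s+1)(t+1)u^3<8(t+1)^3u^{3/2}\log_5n .$$
The function $(t+1)^2/t^{3/2}$ increases for $t\ge3$, and $t\le s^2$. It follows that
$$(s+1)\sqrt s<8(1+s^{-2})^2\log_5n<8.2\,\big(2\log_5(s^2+1)-1\big).$$
At $s=12$, the left side exceeds 45 and the right side is less than 43. For $s\ge12$, their derivatives are greater than 5 and less than 2 respectively. This is a contradiction.

**Case 2b: $\pi>\beta$.** Now $\pi\ge5\beta$, and $\beta\le2\sqrt u$ by (9). Since $h^2\equiv-2\pmod{u+1}$, (7) gives a positive integer $c$ with
$$2\beta^2+\gamma^2=c(u+1),\qquad 2\beta^2<c(u+1)<3\beta^2.\tag{10}$$
Using $h<2(u+1)$, we get $\gamma^2\le h^2/(25\beta^2)<u+1$. Hence $c<9$. Modulo 8 we have $c(u+1)\equiv3$, while $u+1\equiv1$ or $3$. So $c\in\{1,3\}$.

Modulo $\beta$, we have $\gamma^2\equiv-2kc$ and $(2k)^4=4u^2\equiv-4$. Thus
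$$\beta\mid\gamma^8+4c^4.\tag{11}$$

Suppose $\gamma=1$. If $c=1$, then $u=2\beta^2$, contradicting $p\nmid u$. If $c=3$, then $\beta^2=3k^2+1$, and (11) gives $\beta\in\{5,13,25\}$. Then $k^2\in\{8,56,208\}$, which is impossible.

So $\gamma\ge5$ and $\beta\ge13$. Hence $h\ge325$ and $|k|\ge13$. It follows that $h<1.17\,\bar h$ and $h<1.08\,(u+1)$. By (10),
$$\frac{4j}{\pi}<\frac{4\beta^2\pi}{(u+1)\bar h}<\frac{2ch}{\gamma\bar h}<\frac{2.34\,c}{\gamma},\qquad \frac{z^2}{\pi^2}<\frac{2h}{25\beta^2}<\frac{0.26}{c}.$$
So (8) gives
$$1<2.34\,c/\gamma+\sqrt{0.26/c}.$$
This fails for $c=1$, and also for $c=3$ with $\gamma\ge13$. Since all prime factors of $\gamma$ are $1$ modulo 4, only $c=3$, $\gamma=5$ remains.

By (11), $\beta$ then divides $5^8+324=13\cdot17\cdot29\cdot61$. So $\beta=p$, and $\pi\ge\beta^2$. By (10), $h=5\pi\ge5\beta^2>5(u+1)$, a final contradiction.

No counterexample exists, and the Theorem is proved. ∎
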